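# Random sorting networks: global fluctuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The swaps of a uniformly random sorting network on $n$ elements are known to obey a semicircle law. We study the fluctuations around this law. We compute the asymptotic covariance of two swaps at an arbitrary time distance and deduce the limiting covariance of the linear statistics, which is diagonal in an explicit Fourier–Chebyshev basis. We prove that the fluctuations are jointly Gaussian at all non-zero time frequencies. The starting point is an exact formula expressing the two-point function of the swaps through the trajectory of the middle wire of a braid move.

## 1. Introduction

### 1.1. Motivation

Let $\tau_k=(k,k+1)\in\mathfrak S_n$ and $N=\binom n2$. A *sorting network* is a word $(s_1,\dots,s_N)$ such that $\tau_{s_1}\cdots\tau_{s_N}$ is the reverse permutation. We draw a word as $n$ wires, in which the wires at positions $s_i$ and $s_i+1$ cross at step $i$. Sorting networks are the words in which every two wires cross exactly once. Throughout, $s$ is a uniformly random element of the set $\Omega_n$ of sorting networks.

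Two asymptotic regimes are well understood. At the global scale, Angel, Holroyd, Romik and Virág [AHRV] proved that the empirical measure of the points $(i/N,\,2s_i/n-1)$ converges to $dt\otimes\mu$, where
$$\mu(dx)=\tfrac2\pi\sqrt{1-x^2}\,dx .$$
Dauvergne [D] proved that the wires approach sine curves. At the local scale, the bulk limit was constructed in [ADHV, GR]. The spacings between swaps were identified with random matrix laws by Rozinov [Ro], Gorin and Rahman [GR], and Gorin and Xu [GX].

For random matrices and random tilings, these two kinds of results are accompanied by a third: a central limit theorem for the global fluctuations. To our knowledge, no such theorem, and no formula for its covariance, has been available for sorting networks. The one exception is the statistic $\sum_i s_i$, whose variance can be read from an identity of Fomin and Kirillov [FK].

The difficulty lies in the Edelman–Greene bijection [EG] with staircase Young tableaux. It displays the first occurrence of each swap directly, but a general swap $s_i$ appears only after $i-1$ jeu de taquin slides. Gorin and Xu point to a related obstacle to joint laws at the edge. The Gaussian fluctuations of the tableaux themselves [Ra] therefore do not transfer to the network. The local limit does not suffice either: the variance is affected by correlations of order $1/N$ between swaps a macroscopic time apart.

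In this paper we compute these correlations and prove a central limit theorem.

### 1.2. Main results

Put $x(k)=2k/n-1$ and $x_i=x(s_i)$. We write $\mathbf i=\sqrt{-1}$, and $f_t=f(t,\cdot)$ for a function of $(t,x)$.

**Definition 1.1.** Let $\mathcal F$ be the space of real functions on $[0,1]\times[-1,1]$ for which $t\mapsto f_t$ is a piecewise continuous map into $C^1[-1,1]$. The *linear statistic* and the *static part* of $f\in\mathcal F$ are
$$\mathcal L_n(f)=\frac1{\sqrt N}\sum_{i=1}^N\Big(f(\tfrac iN,x_i)-\mathbb Ef(\tfrac iN,x_i)\Big),\qquad \bar f(x)=\int_0^1\frac{f(t,x)+f(t,-x)}2\,dt .$$

Let $U_\ell$ be the Chebyshev polynomials of the second kind, which are orthonormal for $\mu$. The functions
$$e_{m,\ell}(t,x)=e^{\mathbf i\pi mt}U_\ell(x),\qquad \ell\ge0,\quad m\in\mathbb Z,\quad m\equiv \ell \pmod 2,$$
form an orthonormal basis of $L^2(dt\otimes\mu)$. Denote the coefficients of $f$ by $\hat f_{m,\ell}$. The static part $\bar f$ is the sum of the terms with $m=0$.

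For $\ell\ge1$ let $J_\ell=\{-\ell+1,-\ell+3,\dots,\ell-1\}$, and define
$$S_{m,\ell}=1-(\ell+1)\mathbf 1_{m=0}-\frac4{\pi^2(\ell+1)}\sum_{j\in J_\ell}\frac{(\ell+1)^2-j^2}{m^2-j^2},\tag{1.1}$$
$$\sigma(f,h)=\sum_{\ell\ge1}\ \sum_{m\equiv\ell}S_{m,\ell}\,\hat f_{m,\ell}\,\overline{\hat h_{m,\ell}} .\tag{1.2}$$
We will see that $0\le S_{m,\ell}\le1$. Independent swaps would give $S_{m,\ell}=1$, whereas here, for example, $S_{m,1}=1-\frac8{\pi^2m^2}$ and $S_{0,2}=\frac{64}{3\pi^2}-2$.

**Theorem 1.2 (Global fluctuations).** *Let $f,h\in\mathcal F$ and $n\to\infty$.*

*(a) We have $\mathbb E[\mathcal L_n(f)\mathcal L_n(h)]\to\sigma(f,h)$.*

*(b) The variable $\mathcal L_n(f-\bar f)$ converges in law to a centered Gaussian variable, and it is asymptotically independent of the static statistics:*
$$\mathbb E\,e^{\mathbf i\mathcal L_n(f-\bar f)+\mathbf i\mathcal L_n(\bar h)}=e^{-\frac12\sigma(f-\bar f,\,f-\bar f)}\ \mathbb E\,e^{\mathbf i\mathcal L_n(\bar h)}+o(1).$$

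By linearity, the convergence in (b) holds jointly for any finite number of test functions.

**Remark 1.3.** For the static statistics $\mathcal L_n(\bar h)$ we determine the limiting covariance and prove independence from all other modes. We expect them to be Gaussian too, but we do not prove this.

Call four wires *reentrant* if the network they induce has three swaps in its middle row. Otherwise it has two. This is Warrington's version [W] of Sylvester's four-point problem. Angel and Holroyd [AH] proved that the number $R_n$ of reentrant quadruples has mean $\frac14\binom n4$.

**Corollary 1.4.** *(a) Let $g\in C^1[-1,1]$ be odd. The process $N^{-1/2}\sum_{i\le tN}g(x_i)$, $t\in[0,1]$, converges in finite-dimensional distributions to a centered Gaussian process. For $g(x)=x$ its variance is $\frac t4-\frac{t^2}2+\frac{t^3}3$. For even $g$, the same convergence holds after centering and subtracting $t$ times the value at $t=1$.*

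*(b) We have $\operatorname{Var}R_n\sim\big(\frac1{24\pi^2}-\frac1{256}\big)n^6$.*

The covariance comes from a statement about individual pairs of swaps. Let $(X,V)$ have density $\frac2\pi(1-x^2-v^2)$ on the unit disk, and set
$$X_u=X\cos\pi u+V\sin\pi u .\tag{1.3}$$
For $g,h\in C^1[-1,1]$ define
$$\mathcal C_t(g,h)=-\operatorname{Cov}_\mu(g,h)-\frac14\iint\frac{g(x)-g(y)}{x-y}\,\frac{h(x)-h(y)}{x-y}\,\mu(dx)\mu(dy)+\int_0^t\mathbb E\big[g'(X_0)h'(X_u)\big]du .\tag{1.4}$$

**Theorem 1.5 (Two-point function).** *As $n\to\infty$, uniformly in $1\le d\le N-1$,*
$$N\operatorname{Cov}\big(g(x_1),h(x_{1+d})\big)=\mathcal C_{d/N}(g,h)+o(1).$$
*Moreover, for $\ell,\ell'\ge1$ we have $\mathcal C_t(U_\ell,U_{\ell'})=\mathbf 1_{\ell=\ell'}\,C_\ell(t)$, where*
$$C_\ell(t)=-(\ell+1)+\frac4{\ell+1}\int_0^tU_\ell'(\cos\pi u)\,du .$$

**Remark 1.6.** Almost surely $|\arccos X_u-\arccos X_0|<\pi u$ for $u>0$. Hence, if the supports of $g$ and $h$ are at distance at least $\pi t$ in the variable $\arccos x$, then $\mathcal C_t(g,h)=\mathcal C_0(g,h)$. Outside this light cone, distant swaps are correlated in the same way as consecutive ones.

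The curve (1.3) is the limit of a particular wire. Let $\mathbb P^{\rm br}$ be the uniform measure on the networks that begin with a *braid* $(a,a+1,a)$ for some $a$. The *middle wire* of such a network is the one starting at position $a+1$. Let $\gamma_j$ be its position after $j+3$ swaps, for $0\le j\le N-3$. In particular $\gamma_0=a+1$. Write $\nabla g(k)=g(k)-g(k-1)$.

**Theorem 1.7 (Exact formula).** *Let $n\ge3$ and $1\le d\le N-2$. For any functions $g,h$ on $\{1,\dots,n-1\}$,*
$$\mathbb E\big[g(s_1)h(s_{d+2})\big]-\mathbb E\big[g(s_1)h(s_{d+1})\big]=\frac{\mathbb E^{\rm br}\big[\nabla g(\gamma_0)\,\nabla h(\gamma_{d-1})\big]}{2(N-2)} .\tag{1.5}$$
*Under $\mathbb P^{\rm br}$ the pair $(\gamma_0,\gamma_j)$ is exchangeable for every $j$. In particular, the law of $\gamma_j$ does not depend on $j$.*

### 1.3. Methods

The proof of Theorem 1.2 has four steps.

- Exchanging two commuting adjacent swaps preserves $\Omega_n$. This gives an integration by parts in time, with an error term coming from the pairs $(a,a+1)$ and $(a+1,a)$.
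- We evaluate this error exactly by inserting an extra swap next to the middle wire of a braid (Lemma 3.1).
- We show that the middle wire converges to (1.3), independently of the linear statistics (Proposition 4.1). Here we use [ADHV, DV, D]. The law of $(X,V)$ is forced by the exchangeability in Theorem 1.7.
- The integration by parts then becomes the differential equation for a Gaussian characteristic function, as in the method of Stein and Tikhomirov [T].

The cancellation in Lemma 3.1 is the one behind the transition equation of Lascoux and Schützenberger [LS], Little's bijection [L], and flips in subword complexes [KM]. What we add is that it survives the insertion of an arbitrary test function when it is applied to the middle wire of a braid.

## 2. Preliminaries

### 2.1. Symmetries

Extend $s$ to all integer times by $s_{i+N}=n-s_i$, so that $x_{i+N}=-x_i$. Any $N$ consecutive terms form a uniformly random sorting network [AHRV, Theorem 1(i)]. We refer to this as stationarity. Reversing a word also preserves $\Omega_n$.

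Let $w_k(i)$ be the position, after $i$ swaps, of the wire that starts at $k$. Put
$$y_k(t)=x\big(w_k(\lfloor tN\rfloor)\big),\qquad V_k=y_k(\tfrac12).$$

### 2.2. The first swaps

The Edelman–Greene bijection [EG] reads a network from a standard Young tableau $T$ of shape $(n-1,\dots,1)$, whose corners are $c_k=(n-k,k)$. At each step we record the index of the corner holding $N$ and delete this entry. We move the hole to $(1,1)$ by repeatedly filling it with the larger of its upper and left neighbors. We then add $1$ to all entries and put $1$ in the hole.

In particular, the letter $k$ first occurs at time $N+1-T(c_k)$.

**Lemma 2.1.** *Let*
$$p_k=\frac1N\,\frac{(2k-1)!!\,(2n-2k-1)!!}{(2k-2)!!\,(2n-2k-2)!!},\qquad \alpha_j=\frac{(2j+3)!!}{3\,(2j)!!}.$$

*(a) For distinct $k_1,\dots,k_r$,*
$$\mathbb P(s_1=k_1,\dots,s_r=k_r)=\prod_{i=1}^r\frac{Np_{k_i}}{N+1-i}\ \prod_{i<j}\frac{4(k_i-k_j)^2}{4(k_i-k_j)^2-1}.$$

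*(b) The probability that $s$ begins with $(a,a+1,a)$ is $\dfrac{3\alpha_{a-1}\alpha_{n-2-a}}{N(N-1)(N-2)}$. These probabilities sum to $\dfrac1{2(N-2)}$.*

*(c) Let $n\ge4$ and $4\le L\le N$. Given that $s$ begins with $(a,a+1,a)$, the probability that one of $s_4,\dots,s_L$ lies in $\{a-1,a,a+1,a+2\}$ is $O(L/n)$, uniformly in $a$.*

The case $r=1$ of (a) is [AHRV, Proposition 9], and the sum in (b) is Reiner's formula [Re].

*Proof.* A partition $\lambda$ with at most $n$ rows has
$$|\lambda|!\ \prod_{i<j}(l_i-l_j)\Big/\prod_i l_i!$$
standard tableaux, where $l_i=\lambda_i+n-i$. For the staircase, the $l_i$ are $0,2,\dots,2n-2$. Removing $c_k$ replaces $2k$ by $2k-1$. The event in (a) says that $T(c_{k_i})=N+1-i$ for each $i$, and the formula follows.

Suppose $N$ and $N-1$ occupy $c_a$ and $c_{a+1}$. Then $N-2$ lies either in another corner $c_k$, which gives $s_3=k$, or in the box $(n-a-1,a)$. In the second case the first slide moves it to $c_a$, so $s_3=a$.

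Let $\lambda$ be the staircase with these three boxes removed. It is obtained by replacing $2a+2$ with $2a-1$, which gives the formula in (b). Since $\alpha_j$ is the coefficient of $z^j$ in $(1-z)^{-5/2}$,
$$\sum_a\alpha_{a-1}\alpha_{n-2-a}=\binom{n+1}4=\frac{N(N-1)}6 .$$
This proves (b).

The three wires of the braid cannot cross each other again. Hence the event in (c) forces $a-1$ or $a+2$ to occur by time $L$. Let $k$ be one of these two letters, provided $1\le k\le n-1$.

Conditionally, $T$ restricts to a uniform tableau of shape $\lambda$. The probability that $T(c_k)=j$ is non-decreasing in $j\le N-3$, because exchanging $j$ and $j+1$ is an injection. At $j=N-3$ it equals $\frac85\frac N{N-3}p_k$, by the formula above. Stirling's formula gives $\max_kp_k=O(1/n)$, and (c) follows. ∎

Stirling's formula also shows that $x_1$ converges in law to $\mu$. Under $\mathbb P^{\rm br}$, the variable $x(\gamma_0)$ converges in law to the density $\frac8{3\pi}(1-x^2)^{3/2}$.

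The right side of (a) is at least $\prod_ip_{k_i}$. So, for fixed $r$, the law of $r$ consecutive swaps is within $O(1/n)$ of the product law in total variation. Cut time into blocks of length $r$, use stationarity, and let $n\to\infty$ and then $r\to\infty$. For continuous $\phi$ this gives
$$\frac1N\sum_{i=1}^N\phi(\tfrac iN,x_i,x_{i+1})\longrightarrow\int_0^1\!\!\iint\phi(t,x,y)\,\mu(dx)\mu(dy)\,dt\quad\text{in }L^1.\tag{2.1}$$

### 2.3. Global and local limits of the wires

We use two known results.

**Theorem 2.2** ([D, Theorem 1]). *In probability,*
$$\max_k\ \sup_{t\in[0,1]}\big|y_k(t)-x(k)\cos\pi t-V_k\sin\pi t\big|\to0 .$$

**Theorem 2.3** ([ADHV, Theorem 1], [DV, Sections 2–3], [D, Theorem 7]). *There is a random family $(Z_k(t))_{k\in\mathbb Z,\,t\ge0}$ of nearest-neighbor paths in $\mathbb Z$, with $Z_k(0)=k$, that has the following properties.*

*(a) If $x(k_n)\to x\in(-1,1)$, then the paths*
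$$t\mapsto w_{k_n+k}\big(\lfloor nt/\sqrt{1-x^2}\rfloor\big)-k_n$$
*converge jointly in law to the $Z_k$, in the Skorokhod topology.*

*(b) The sequence of paths $(Z_k-k)_{k\in\mathbb Z}$ is stationary and ergodic. A fixed time is almost surely not a jump time.*

*(c) The expected number of jumps of $Z_0$ in $[0,t]$ is $8t/\pi$.*

*(d) Almost surely $Z_0(t)/t$ converges as $t\to\infty$. The limit $S$ has the arcsine law on $[-\pi,\pi]$.*

The paths are integer-valued. Therefore, in (a), the sequence of positions visited by each wire up to a fixed rescaled time also converges in law.

## 3. The middle wire of a braid

### 3.1. Inserting a swap

Fix $1\le a\le n-2$. Let $\mathcal B_a$ be the set of words $v$ with $(a,a+1,a,v)\in\Omega_n$.

In the diagram of $v$, name the wires by their starting positions. The wires $a,a+1,a+2$ do not cross one another, and every other pair crosses once. The middle wire $a+1$ is at position $\gamma_j$ after $j$ letters of $v$. It stays between the wires $a$ and $a+2$, so
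$$2\le\gamma_j\le n-1 .$$

For $0\le j\le N-3$, let $v^{j,+}$ be obtained by inserting the letter $\gamma_j$ after the first $j$ letters of $v$. Let $v^{j,-}$ be obtained by inserting $\gamma_j-1$ at the same place. These words need not be reduced.

**Lemma 3.1.** *For every function $\Psi$ on words of length $N-2$,*
$$\sum_{u:\,(a+1,a,u)\in\Omega_n}\Psi(u)\ -\sum_{u:\,(a,a+1,u)\in\Omega_n}\Psi(u)\ =\ \sum_{v\in\mathcal B_a}\sum_{j=0}^{N-3}\Big(\Psi(v^{j,+})-\Psi(v^{j,-})\Big).$$

*Proof.* The inserted letter crosses the middle wire with a neighbor $b$. The neighbor lies above the middle wire for the sign $+$, and below it for the sign $-$. The effect on the permutation is to exchange the endpoints of these two wires. We sort the triples $(v,j,\pm)$ according to $b$.

Suppose $b=a+2$. Then the sign is $+$, and $u=v^{j,+}$ has the same product as $(a+1,v)$. By the braid relation, $(a+1,a,u)$ has the same product as $(a,a+1,a,v)$. It has $N$ letters, so it belongs to $\Omega_n$.

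Conversely, let $(a+1,a,u)\in\Omega_n$. The wires of $u$ starting at $a+1$ and $a+2$ cross exactly once. Deleting that letter recovers a unique triple with $b=a+2$. Hence these triples contribute the first sum on the left.

In the same way, the triples with $b=a$ have sign $-$ and contribute the second sum.

Now let $b\notin\{a,a+2\}$. Then $b$ already crosses the middle wire in $v$. In $u=v^{j,\pm}$ the wires starting at $a+1$ and $b$ therefore cross exactly twice. Deleting either crossing gives a word in $\mathcal B_a$, and so represents $u$ by a triple with the same $b$.

Passing from one deletion to the other is an involution on these triples. When the earlier crossing is deleted, $b$ is on its initial side of the middle wire at the place of deletion. When the later one is deleted, $b$ is on the opposite side. The involution thus preserves $u$ and reverses the sign, so these triples cancel. ∎

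### 3.2. Proof of Theorem 1.7

By stationarity, the left side of (1.5) equals
$$\mathbb E\big[(g(s_1)-g(s_2))\,h(s_{d+2})\big].$$
The networks with $|s_1-s_2|\ge2$ cancel in pairs, by exchanging their first two letters.

For the remaining networks, apply Lemma 3.1 with $\Psi(u)=h(u_d)$ and multiply by $\nabla g(a+1)$. The words $v^{j,+}$ and $v^{j,-}$ differ only in their $(j+1)$-st letter, so only $j=d-1$ contributes. The expectation becomes
$$\frac1{|\Omega_n|}\sum_a\sum_{v\in\mathcal B_a}\nabla g(\gamma_0)\,\nabla h(\gamma_{d-1}).$$
Lemma 2.1(b) turns this into (1.5).

By reversal and stationarity, the left side of (1.5) is symmetric in $g$ and $h$. Since $\nabla g$ and $\nabla h$ are arbitrary functions on $\{2,\dots,n-1\}$, the pair $(\gamma_0,\gamma_{d-1})$ is exchangeable. ∎

**Remark 3.2.** Take $g(k)=h(k)=k$. Then (1.5) shows that $\operatorname{Cov}(s_1,s_{1+d})$ is linear in $d$. It changes sign under $d\mapsto N-d$, so
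$$\operatorname{Cov}(s_1,s_{1+d})=\frac{2d-N}{4(N-2)},\qquad 1\le d\le N-1 .$$

## 4. Limit of the middle wire

### 4.1. Statement of the result

Under $\mathbb P^{\rm br}$, put $\mathsf X_n(u)=x(\gamma_{\lfloor(N-2)u\rfloor})$ for $u\in[0,1)$.

Call a sequence of functions $\Phi_n:\Omega_n\to\mathbb C$ *stable* if $|\Phi_n|\le1$ and $\max|\Phi_n(s)-\Phi_n(s')|\to0$. The maximum is over pairs of networks such that $s'$ is obtained from $s$ by moving three of its first $n$ letters to the front.

**Proposition 4.1.** *Let $\psi$ be a bounded function of a path on $[0,1)$ that is Lipschitz in the uniform norm. Let $\Phi_n$ be stable. With $X_\bullet$ given by (1.3),*
$$\mathbb E^{\rm br}\big[\psi(\mathsf X_n)\,\Phi_n\big]=\mathbb E\psi(X_\bullet)\cdot\mathbb E\Phi_n+o(1).$$

### 4.2. Global slopes are local

For an integer $T\ge1$, let
$$W_k^T=\frac{w_k(Tn)-k}{\pi T}.$$
Let $K$ be uniform on $\{1,\dots,n\}$ and independent of $s$.

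**Lemma 4.2.** *We have $\lim_{T\to\infty}\limsup_{n\to\infty}\mathbb E|W_K^T-V_K|=0$.*

*Proof.* Let $\xi$ be uniform on $[-1,1]$ and independent of $Z$. Let $Q_n$ be the number of jumps of wire $K$ in the first $n$ steps. Then $\mathbb EQ_n=2$.

By Theorem 2.3, $Q_n$ converges in law to a variable of mean $\frac8\pi\mathbb E\sqrt{1-\xi^2}=2$. Hence the $Q_n$ are uniformly integrable. By stationarity, $|W_K^T|$ is bounded by an average of $T$ copies of $Q_n$. So the $W_K^T$ are uniformly integrable, jointly in $n$ and $T$.

As $n\to\infty$ and then $T\to\infty$, the variable $W^T_K$ converges in law to $\sqrt{1-\xi^2}\,S/\pi$. This limit lies in $[-1,1]$ and has second moment $\frac13$. Let $\widetilde W$ be $W_K^T$ truncated to $[-1,1]$. In this iterated limit,
$$\mathbb E|W_K^T-\widetilde W|\to0,\qquad \mathbb E\widetilde W^2\to\tfrac13,\qquad \mathbb EV_K^2\to\tfrac13 .\tag{4.1}$$
The last statement holds because $V_K$ is uniform on $\{x(1),\dots,x(n)\}$.

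We claim that $\mathbb E[W_K^TV_K]\to\frac13$ for each fixed $T$. Fix $\varepsilon\in(0,\frac12)$ and let $M=\lfloor\varepsilon N/(Tn)\rfloor$. For $0\le r<M$ put
$$W^{(r)}=\frac{w_K((r+1)Tn)-w_K(rTn)}{\pi T},\qquad V^{(r)}=x\big(w_K(rTn+\lfloor N/2\rfloor)\big).$$
By stationarity, each pair $(W^{(r)},V^{(r)})$ has the law of $(W_K^T,V_K)$.

Theorem 2.2 gives $\max_r|V^{(r)}-V_K|\le O(\varepsilon)+o_{\mathbb P}(1)$. By telescoping, it also gives
$$\frac1M\sum_{r<M}W^{(r)}=\frac{y_K(\varepsilon)-y_K(0)}{\pi\varepsilon}+o(1)=V_K+O(\varepsilon)+o_{\mathbb P}(1).$$
Using uniform integrability,
$$\mathbb E[W_K^TV_K]=\frac1M\sum_{r<M}\mathbb E[W^{(r)}V^{(r)}]=\mathbb EV_K^2+O(\varepsilon)+o(1).$$
This proves the claim. Together with (4.1), it gives $\mathbb E(\widetilde W-V_K)^2\to0$ in the iterated limit, and the lemma follows. ∎

### 4.3. Proof of Proposition 4.1

**Step 1. Removing the conditioning.** Fix $\eta\in(0,1)$ and let $L=\lfloor\eta n\rfloor$.

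Let $\mathcal E_a$ be the event that the letters among $s_1,\dots,s_L$ lying in $\{a-1,a,a+1,a+2\}$ are exactly $a,a+1,a$, in this order. Under $\mathbb P^{\rm br}$, let $\mathcal G$ be the event that $\mathcal E_a$ holds for the initial braid. Lemma 2.1(c) gives $\mathbb P^{\rm br}(\mathcal G^c)=O(\eta)$.

On $\mathcal E_a$, the three letters commute with all the other letters among the first $L$. Moving them to the front is a $\binom L3$-to-one map from $\mathcal E_a$ onto the part of $\mathcal G$ with initial letter $a$. This map changes $\Phi_n$ by $o(1)$. The path $\mathsf X_n$ of the image is within $O(1/n)$ of the original path $y_{a+1}$.

Since $\binom L3/(2(N-2))\sim\eta^3n/6$, Lemma 2.1(b) gives
$$\mathbb E^{\rm br}\big[\psi(\mathsf X_n)\Phi_n;\,\mathcal G\big]=\frac6{\eta^3}\,\mathbb E[\Gamma_n\Phi_n]+o(1),\qquad \Gamma_n=\frac1n\sum_a\mathbf 1_{\mathcal E_a}\,\psi(y_{a+1}).\tag{4.2}$$

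**Step 2. Concentration of $\Gamma_n$.** We show that $\mathbb E|\Gamma_n-\mathbb E\Gamma_n|\to0$.

Let $\varphi(x,v)$ be the value of $\psi$ on the path $u\mapsto x\cos\pi u+v\sin\pi u$. By Theorem 2.2 and Lemma 4.2, we may replace $\Gamma_n$ by
$$\frac1n\sum_a\zeta_a,\qquad \zeta_a=\mathbf 1_{\mathcal E_a}\,\varphi\big(x(a+1),W_{a+1}^T\big).$$
The $L^1$ error tends to zero as $n\to\infty$ and then $T\to\infty$. So it suffices to treat this average for fixed $T$.

The event $\mathcal E_a$ is determined by the sequences of positions visited by the wires $a,a+1,a+2$ up to time $L$. Fix $x\in(-1,1)$ and let $k_n=\lfloor n(1+x)/2\rfloor$. By Theorem 2.3(a,b), the sequence $(\zeta_{k_n+r})_{r\in\mathbb Z}$ converges in law to a bounded stationary ergodic sequence. The ergodic theorem gives
$$\lim_{M\to\infty}\ \limsup_{n\to\infty}\ \mathbb E\Big|\frac1M\sum_{r<M}\big(\zeta_{k_n+r}-\mathbb E\zeta_{k_n+r}\big)\Big|=0 .$$
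The full average is, up to $O(M/n)$, the mean over $x$ of these block averages. Integrating over $x$ proves the concentration.

Compare (4.2) with the same formula for $\Phi_n=1$, and then let $\eta\to0$. We obtain
$$\mathbb E^{\rm br}[\psi(\mathsf X_n)\Phi_n]=\mathbb E^{\rm br}\psi(\mathsf X_n)\cdot\mathbb E\Phi_n+o(1).$$

**Step 3. Identification of the limit.** Apply (4.2) with $\Phi_n=1$ and
$$\psi(y)=\min\Big\{1,\ \sup_u\big|y(u)-y(0)\cos\pi u-y(\tfrac12)\sin\pi u\big|\Big\}.$$
Theorem 2.2 gives $\Gamma_n\to0$ in probability. Letting $\eta\to0$, we get $\mathbb E^{\rm br}\psi(\mathsf X_n)\to0$.

The pairs $(\mathsf X_n(0),\mathsf X_n(\frac12))$ are bounded. Along any subsequence on which they converge in law, say to $(X',V')$, the path $\mathsf X_n$ converges to $X'\cos\pi u+V'\sin\pi u$.

By Theorem 1.7, the law of $\mathsf X_n(u)$ does not depend on $u$. Thus $X'\cos\pi u+V'\sin\pi u$ has density $\frac8{3\pi}(1-x^2)^{3/2}$ for every $u\in[0,1)$. The vector $(X,V)$ in (1.3) has the same one-dimensional projections. By the Cramér–Wold theorem, $(X',V')$ has the law of $(X,V)$. ∎

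## 5. Asymptotics for linear statistics

### 5.1. Proof of Theorem 1.5

We start with $d=1$. Write $g_k=g(x(k))$ and $h_k=h(x(k))$, and subtract constants so that both have mean zero under $(p_k)$. Let
$$A_{kl}=\frac{p_kp_l}{4(k-l)^2-1}.$$
Lemma 2.1(a) gives
$$\mathbb P(s_1=k,s_2=l)=\frac N{N-1}\,(p_kp_l+A_{kl}),$$
and this also holds for $k=l$, when both sides vanish. Summing over $l$ gives $\sum_lA_{kl}=-p_k/N$. Therefore
$$(N-1)\operatorname{Cov}\big(g(x_1),h(x_2)\big)=-\sum_kp_kg_kh_k-\frac N2\sum_{k,l}A_{kl}(g_k-g_l)(h_k-h_l).$$
Since $4(k-l)^2=n^2(x(k)-x(l))^2$, the right side converges to $\mathcal C_0(g,h)$.

For general $d$, sum (1.5) over smaller time distances. Uniformly in $d$,
$$N\operatorname{Cov}\big(g(x_1),h(x_{1+d})\big)-N\operatorname{Cov}\big(g(x_1),h(x_2)\big)=\int_0^{d/N}\mathbb E^{\rm br}\big[g'(\mathsf X_n(0))\,h'(\mathsf X_n(u))\big]du+o(1).$$
Proposition 4.1 with $\Phi_n=1$, together with bounded convergence, proves the first assertion. The same two formulas show that
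$$N\big|\operatorname{Cov}(g(x_1),h(x_{1+d}))\big|\le \text{const}\cdot\|g\|_{C^1}\|h\|_{C^1}.$$
Hence the convergence is uniform over compact subsets of $C^1$.

It remains to diagonalize (1.4). The generating function $\sum_\ell U_\ell(x)z^\ell=(1-2xz+z^2)^{-1}$ gives
$$\frac{U_\ell(x)-U_\ell(y)}{x-y}=2\sum_{i+j=\ell-1}U_i(x)U_j(y).$$
So $\mathcal C_0(U_\ell,U_{\ell'})=-(\ell+1)\mathbf 1_{\ell=\ell'}$.

Next, $(X,V)$ has the law of two coordinates of a uniform point $\omega$ on the unit sphere in $\mathbb R^6$. The derivative $U_\ell'$ equals $2G_{\ell-1}$, where $G_r$ is the Gegenbauer polynomial with parameter $2$. For unit vectors $b,b'$, the reproducing property of zonal harmonics on this sphere [DX, Chapter 1] reads
$$\mathbb E\big[G_r(\langle\omega,b\rangle)\,G_{r'}(\langle\omega,b'\rangle)\big]=\mathbf 1_{r=r'}\,\frac2{r+2}\,G_r(\langle b,b'\rangle).$$
Consequently,
$$\mathbb E\big[U_\ell'(X_0)U_{\ell'}'(X_u)\big]=\mathbf 1_{\ell=\ell'}\,\frac4{\ell+1}\,U_\ell'(\cos\pi u),$$
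which completes the proof. ∎

### 5.2. Proof of Theorem 1.2(a)

Theorem 1.5 and stationarity give
$$\mathbb E[\mathcal L_n(f)\mathcal L_n(h)]\longrightarrow\tilde\sigma(f,h):=\int_0^1\operatorname{Cov}_\mu(f_t,h_t)\,dt+\int_0^1\!\!\int_0^1\mathcal C_{|t-u|}(f_t,h_u)\,dt\,du.\tag{5.1}$$
We must show that $\tilde\sigma=\sigma$.

Let $\mathcal P$ be the space of real-valued finite combinations of the $e_{m,\ell}$. We regard them as functions of $t\in\mathbb R$, so that $f(t+1,-x)=f(t,x)$.

Differentiating the generating function of the $U_\ell$ gives
$$U_\ell'(\cos\theta)=\frac12\sum_{j\in J_\ell}\big((\ell+1)^2-j^2\big)\cos j\theta .\tag{5.2}$$
It follows that $C_\ell(1-u)=(-1)^\ell C_\ell(u)$. For $f,h\in\mathcal P$, formula (5.1) can therefore be rewritten as
$$\tilde\sigma(f,h)=\int_0^1\operatorname{Cov}_\mu(f_t,h_t)\,dt+\int_0^1\!\!\int_0^1\mathcal C_u(f_t,h_{t+u})\,du\,dt.\tag{5.3}$$
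This form is diagonal in the basis $e_{m,\ell}$. Its eigenvalue is $0$ for $\ell=0$, and for $\ell\ge1$ it is
$$1+\int_0^1C_\ell(u)\cos(\pi mu)\,du.$$
For $m+j$ odd we have $\int_0^1\cos(\pi ju)\sin(\pi mu)\,du=\frac{2m}{\pi(m^2-j^2)}$. Using (5.2), and integrating by parts when $m\ne0$, we find that the eigenvalue is $S_{m,\ell}$.

These eigenvalues are limits of variances, so they are non-negative. They are at most $1$, as follows.

- For $m=0$, use $\sum_{j\text{ odd}}j^{-2}=\pi^2/4$.
- For $|m|>\ell$, every term of the sum in (1.1) is positive.
- For $0<|m|\le\ell$, that sum equals $\ell+\frac{(\ell+1)^2-m^2}{|m|}\sum_{j\in J_\ell}\frac1{|m|-j}$. This is positive, because each negative term of the last sum cancels against a positive one.

Both $\sigma$ and $\tilde\sigma$ are thus continuous in the norm $\big(\int_0^1\|f_t\|_{C^1}^2dt\big)^{1/2}$. The space $\mathcal P$ is dense in $\mathcal F$ for this norm, so $\sigma=\tilde\sigma$. ∎

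### 5.3. Integration by parts

**Proposition 5.1.** *Let $f,h\in\mathcal P$ with $\bar f=0$, and let $\Phi=e^{\mathbf i\mathcal L_n(h)}$. Then*
$$\mathbb E[\mathcal L_n(f)\,\Phi]=\mathbf i\,\sigma(f,h)\,\mathbb E\Phi+o(1).$$

*Proof.* Since $\bar f=0$, we can write $f=\partial_tF$ with $F\in\mathcal P$. Put
$$D_i=F(\tfrac iN,x_i)-F(\tfrac iN,x_{i+1}).$$
Then $\mathbb ED_i=0$. By periodicity,
$$\sum_{i=1}^ND_i=\sum_{i=1}^N\Big(F(\tfrac iN,x_i)-F(\tfrac{i-1}N,x_i)\Big)=\frac1N\sum_{i=1}^Nf(\tfrac iN,x_i)+O(N^{-1}).$$
Hence
$$\mathbb E[\mathcal L_n(f)\Phi]=\frac1N\sum_{i=1}^NN^{3/2}\,\mathbb E[D_i\Phi]+O(N^{-1/2}).\tag{5.4}$$

Fix $i$ and put $t=i/N$. For an arbitrary word $u$ of length $N$, define
$$\Phi_i(u)=\exp\Big(\frac{\mathbf i}{\sqrt N}\Big[\sum_{j=1}^Nh\big(t+\tfrac{j-1}N,\,x(u_j)\big)-\sum_{j=1}^N\mathbb Eh(\tfrac jN,x_j)\Big]\Big).$$
Then $\Phi=\Phi_i(s_i,\dots,s_{i+N-1})$, and this word is uniform on $\Omega_n$. We split the expectation according to its first two letters. All error terms below are uniform in $i$.

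**Step 1. Commuting letters.** On the event $|s_i-s_{i+1}|\ge2$, exchanging the two letters preserves the measure and changes the sign of $D_i$. It replaces $\Phi$ by a variable $\Phi'$ with
$$\Phi-\Phi'=-\mathbf iN^{-3/2}\big(\partial_th(t,x_i)-\partial_th(t,x_{i+1})\big)\Phi+O(N^{-5/2}).$$
The complementary event has probability $O(1/n)$. So this part of $N^{3/2}\mathbb E[D_i\Phi]$ equals
$$-\frac{\mathbf i}2\,\mathbb E\Big[D_i\,\big(\partial_th(t,x_i)-\partial_th(t,x_{i+1})\big)\,\Phi\Big]+O(1/n).$$
By (2.1), its contribution to (5.4) is
$$-\mathbf i\int_0^1\operatorname{Cov}_\mu(F_t,\partial_th_t)\,dt\cdot\mathbb E\Phi+o(1)=\mathbf i\int_0^1\operatorname{Cov}_\mu(f_t,h_t)\,dt\cdot\mathbb E\Phi+o(1).\tag{5.5}$$

**Step 2. Non-commuting letters.** If the two letters are $(a+1,a)$, then $D_i=d_a$. If they are $(a,a+1)$, then $D_i=-d_a$. Here
$$d_a=\tfrac2n\,\partial_xF\big(t,x(a+1)\big)+O(n^{-2}).$$
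Let $\Psi_a(u)=\Phi_i(a,a+1,u)$. It differs from $\Phi_i(a+1,a,u)$ by $O(N^{-3/2})$. Using $\Psi_a$ for both orders therefore changes $N^{3/2}\mathbb E[D_i\Phi]$ by $O(n^{-2})$.

Up to this error, Lemma 3.1 shows that the non-commuting part equals
$$\frac{N^{3/2}}{|\Omega_n|}\sum_ad_a\sum_{v\in\mathcal B_a}\sum_{j=0}^{N-3}\Big(\Psi_a(v^{j,+})-\Psi_a(v^{j,-})\Big).\tag{5.6}$$

The words $v^{j,\pm}$ differ in one letter, by one. The word $(a,a+1,v^{j,-})$ is obtained from $(a,a+1,a,v)$ by deleting one letter, inserting one letter, and shifting some letters by one step. This changes $\Phi_i$ by $O(N^{-1/2})$. Consequently,
$$\Psi_a(v^{j,+})-\Psi_a(v^{j,-})=\frac{2\mathbf i}{n\sqrt N}\Big(\partial_xh\big(t+\tfrac jN,\,x(\gamma_j)\big)\,\Phi_i(a,a+1,a,v)+O(1/n)\Big).$$
By Lemma 2.1(b) and $2N/n^2=1+O(1/n)$, the expression (5.6) equals
$$\mathbf i\,\mathbb E^{\rm br}\Big[\partial_xF\big(t,\mathsf X_n(0)\big)\int_0^1\partial_xh\big(t+u,\mathsf X_n(u)\big)\,du\ \cdot\Phi_i\Big]+O(1/n).$$

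The functions $\Phi_i$ are stable, and $\mathbb E\Phi_i=\mathbb E\Phi$. Apply Proposition 4.1 along $i=\lceil tN\rceil$ for each $t\in(0,1]$, and use bounded convergence in $t$. The contribution of the non-commuting letters to (5.4) is
$$\mathbf i\int_0^1\!\!\int_0^1\mathbb E\big[\partial_xF(t,X_0)\,\partial_xh(t+u,X_u)\big]\,du\,dt\cdot\mathbb E\Phi+o(1).\tag{5.7}$$

**Step 3. Matching with the covariance.** By (1.4), the integrand in (5.7) is $\dot{\mathcal C}_u(F_t,h_{t+u})$, where the dot differentiates the form $\mathcal C_u$ in its subscript.

Integrate by parts in $u$. The boundary terms cancel, because $C_\ell(1)=(-1)^\ell C_\ell(0)$ gives $\mathcal C_1(F_t,h_{t+1})=\mathcal C_0(F_t,h_t)$. Then integrate by parts in $t$, using that $\mathcal C_u(F_t,h_{t+u})$ is $1$-periodic in $t$. The double integral in (5.7) becomes
$$\int_0^1\!\!\int_0^1\mathcal C_u(f_t,h_{t+u})\,du\,dt.$$
Adding (5.5) and comparing with (5.3) finishes the proof. ∎

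### 5.4. Proofs of the remaining statements

*Proof of Theorem 1.2(b).* Suppose first that $f,h\in\mathcal P$, and write $f^\circ=f-\bar f$. Put
$$\chi_n(\theta)=\mathbb E\exp\big(\mathbf i\theta\mathcal L_n(f^\circ)+\mathbf i\mathcal L_n(\bar h)\big).$$
By (1.2), $\sigma(f^\circ,\bar h)=0$. Proposition 5.1, applied to $f^\circ$ and $\theta f^\circ+\bar h$, gives
$$\chi_n'(\theta)=-\theta\,\sigma(f^\circ,f^\circ)\,\chi_n(\theta)+\varepsilon_n(\theta),$$
where $\varepsilon_n(\theta)\to0$ for each $\theta$. By part (a), $\varepsilon_n$ is bounded on $[0,1]$ uniformly in $n$. Solving the equation and using bounded convergence,
$$\chi_n(1)=e^{-\sigma(f^\circ,f^\circ)/2}\,\chi_n(0)+o(1).$$

For general $f,h\in\mathcal F$, truncate the expansions in the basis $e_{m,\ell}$. Truncation commutes with taking the static part. By part (a) and $S_{m,\ell}\le1$, the limiting variance of the discarded statistic is at most the squared $L^2(dt\otimes\mu)$ norm of the discarded function. This norm can be made arbitrarily small. ∎

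*Proof of Corollary 1.4.* For (a), apply Theorem 1.2 to linear combinations of the functions $\mathbf 1_{[0,t]}\,g$. The static part of such a function is $0$ for odd $g$ and $tg$ for even $g$. For $g(x)=x=U_1(x)/2$, use (5.1) with $C_1(u)=4u-2$.

For (b), count the ways to choose a crossing together with one wire below it and one wire above it. This gives
$$\sum_{i=1}^N(s_i-1)(n-1-s_i)=2\binom n4+R_n .$$
Since $U_2(x)=4x^2-1$, it follows that $R_n-\mathbb ER_n=-\frac{n^2}{16}\sqrt N\,\mathcal L_n(U_2)$. Therefore $\operatorname{Var}R_n\sim\frac{n^6}{512}S_{0,2}$, as claimed. ∎
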